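\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\lmin}{\lambda_{\min}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}

\title{Contrast-independent upscaling for high-contrast flow problems in the plane, and the contrast threshold in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we ask whether high contrast forces a coarse flow model to carry more than one unknown per block. For a planar random permeability $\kappa\ge I$ with a finite correlation length $\varepsilon$, we prove that it does not. The homogenized equation, and a multiscale method with one basis function per coarse cell, converge at an algebraic rate, with an exponent and a constant that are the same for all such media. No upper bound, moment condition or geometric condition is imposed on $\kappa$. We also show that the representative volume is bounded by a power of the effective permeability, whatever the contrast. For periodic media of arbitrary geometry and contrast $\eta$, the homogenization error is $O(\varepsilon)$ in two dimensions and $O(\varepsilon+\varepsilon^2\log\eta)$ in three, with absolute constants. The term $\varepsilon^2\log\eta$ is sharp.
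\end{abstract}

\section{Introduction}

Flow in a heterogeneous medium is usually computed on a grid much coarser than the variations of the permeability. Upscaling assigns one effective tensor to each coarse block \cite{Dur,WEH}. At high contrast it is common to use several unknowns per block instead. The generalized multiscale finite element method \cite{EGH} and the adaptive discontinuous Galerkin method of Chung, Efendiev and Leung \cite{CEL} select them by local eigenvalue problems, in which separate channels and inclusions produce separate small eigenvalues \cite{EGW}. The contrast-independent estimates of \cite{CEM} require these modes to be kept, and multicontinuum models \cite{EL} turn them into macroscopic variables. For general coefficients, the recent optimal bound on local approximation \cite{HMP} has a rate that deteriorates with the contrast.

In this paper, we study whether the contrast itself makes the additional unknowns necessary. We consider media with a small correlation length $\varepsilon$ and normalize $\kappa\ge I$, as in \cite{CEL}. In the plane, the answer is negative for every stationary random medium with a finite range of dependence. The homogenization error is bounded by a universal power of $\varepsilon$, and one basis function per coarse cell gives convergence in the energy norm (Theorem \ref{thm:main}). The permeability may be unbounded and may have no finite moments. The result covers, uniformly, two-phase media of any contrast at or near a percolation threshold. In three dimensions the contrast does matter. For periodic media we show that it enters only through $\varepsilon^2\log\eta$, whatever the geometry (Theorem \ref{thm:per}).

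Quantitative stochastic homogenization \cite{GO,AS,AKM} was developed with constants that depend on the contrast. Armstrong and Kuusi \cite{AK} proved that homogenization sets in by the scale $\exp(C\log^2(1+\eta))$, and Armstrong, Kuusi and Loher \cite{AKL} reduced this to a power of $\eta$. These are the closest earlier results. They hold in every dimension and admit nonsymmetric and degenerate fields. They assume two-sided bounds on the coefficient or on its coarse-grained matrices, and their length scale grows with the ratio of the bounds. We remove the upper bound altogether for symmetric planar fields, and obtain a length scale that is polynomial in the effective permeability (Theorem \ref{thm:block}).

For deterministic media, Briane and Casado-D\'{\i}az \cite{BC} showed that unbounded planar coefficients produce no nonlocal limits; see \cite{BBC} for the periodic case. These are compactness results without rates. In three dimensions, thin fibers do produce nonlocal limits \cite{BB,CS}. Briane \cite{Br} excluded this effect under a condition on a weighted Poincar\'e constant, and the first Bloch eigenvalue at high contrast was studied in \cite{BV}. The $O(\varepsilon)$ operator estimate at fixed contrast is due to Birman and Suslina \cite{BS}.

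Our analysis follows the subadditive scheme of Armstrong and Smart \cite{AS}, and uses multiscale Poincar\'e estimates as in \cite{AKM} and adapted parallelograms as in \cite{AK}. That scheme compares a Dirichlet and a Neumann block energy. Here the Dirichlet energy is not controlled, so we use the Neumann energy alone. The main new step is to show that when this energy stops decreasing, the Neumann solutions themselves provide cutoff functions of bounded energy. The argument rests on the planar maximum principle, as does \cite{BC}. Exceptional blocks are treated by percolation, in the spirit of \cite{AD}. The three-dimensional estimate uses the selection of good spheres from \cite{BeS}.

The results have limits. They require scale separation, the exponent for random media is small and is not computed, and errors are measured relative to the source and the lower bound of $\kappa$. Three-dimensional random media are not treated.

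The paper is arranged as follows. Section \ref{sec:prelim} introduces the problem and the block quantities. Sections \ref{sec:random} and \ref{sec:periodic} state the results for random and periodic media. Section \ref{sec:examples} gives two examples that show their sharpness. The proofs are in Section \ref{sec:analysis}.

\section{Preliminaries}
\label{sec:prelim}

Let $\kappa$ be a random measurable field of symmetric matrices on $\R^2$. We assume that, almost surely, $\kappa$ is locally bounded and $\kappa\ge I$. We also assume:
\begin{itemize}
\item[(A1)] the law of $\kappa$ is invariant under translations by $\Z^2$;
\item[(A2)] the restrictions of $\kappa$ to two sets at distance at least $1$ are independent.
\end{itemize}
Let $D\subset\R^2$ be a bounded convex domain and let $\kappa_\varepsilon=\kappa(\cdot/\varepsilon)$, $0<\varepsilon\le1$. The flow problem is
\begin{equation}\label{eq:pde}
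-\dv(\kappa_\varepsilon\nabla u)=f\quad\text{in }D,\qquad u=0\quad\text{on }\partial D .
\end{equation}
We write $u=G_\varepsilon f$, $a(u,v)=\int_D\kappa_\varepsilon\nabla u\cdot\nabla v$ and $\|v\|_a^2=a(v,v)$. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the corresponding operator norm, and $|\cdot|$ is the spectral norm of a matrix. The mean of $g$ over $U$ is $(g)_U$. Constants $C$ are absolute, except in statements about \eqref{eq:pde}, where they may depend on $D$.

For a bounded Lipschitz domain $U$, put $\mathcal{E}_U(w)=(\kappa\nabla w\cdot\nabla w)_U$ and define a symmetric matrix $b(U)$ by
\[
q\cdot b(U)q=\max_{w\in H^1(U)}\big(2q\cdot(\nabla w)_U-\mathcal{E}_U(w)\big),\qquad q\in\R^2 .
\]
The maximizer $v(U,q)$ is unique up to a constant and is linear in $q$. It is the $\kappa$-harmonic function with boundary flux $q\cdot n$. Thus $b(U)^{-1}$ is the block permeability computed with uniform flux boundary conditions. We have $0<b(U)\le I$, and the Euler--Lagrange equation gives, for all $w\in H^1(U)$,
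\begin{gather}
(\nabla v(U,q))_U=b(U)q,\qquad \mathcal{E}_U(v(U,q))=q\cdot b(U)q,\qquad |(\nabla w)_U|^2\le|b(U)|\,\mathcal{E}_U(w),\label{eq:basic}\\
q\cdot b(U)q-\big(2q\cdot(\nabla w)_U-\mathcal{E}_U(w)\big)=\mathcal{E}_U\big(w-v(U,q)\big).\label{eq:response}
\end{gather}
If $U$ is partitioned into pieces $U_i$ of equal area, then \eqref{eq:response} yields
\begin{equation}\label{eq:defect}
\avg_i\,\mathcal{E}_{U_i}\big(v(U,q)-v(U_i,q)\big)=q\cdot\Big(\avg_i b(U_i)-b(U)\Big)q .
\end{equation}
For arbitrary disjoint subdomains $U_i\subset U$, the pointwise bound $2q\cdot p-\kappa p\cdot p\le|q|^2$ gives
\begin{equation}\label{eq:subadd}
|U|\,b(U)\le\sum_i|U_i|\,b(U_i)+\Big|U\setminus\bigcup_iU_i\Big|\,I .
\end{equation}

Let $Q_j=(0,2^j)^2$ and $M_j=\E\,b(Q_j)$ for $j\ge0$. By \eqref{eq:defect} and (A1), $M_j$ decreases to a limit $M_\infty\ge0$. If $M_\infty$ is invertible, we call $\kappa^*=M_\infty^{-1}$ the effective permeability. For bounded $\kappa$ it is the usual homogenized matrix \cite{AKM}. For an invertible integer matrix $T$, put $M_j^T=\E\,b(TQ_j)$. Tiling $Q_j$ by translates of $TQ_J$ and using \eqref{eq:subadd}, we obtain
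\begin{equation}\label{eq:tile}
M_j\le M_J^T+C|T|2^{J-j}I .
\end{equation}
Together with the reverse tiling, this shows that $M_j^T\to M_\infty$ for every $T$.

Let $S$ be the average of $b$ over the $4^r$ dyadic subsquares of $Q_k$ of side $2^{k-r}\ge1$. By (A2) these squares fall into four families of independent ones. Hence
\begin{equation}\label{eq:lln}
\E|S-M_{k-r}|^p\le C2^{-pr}\,\E|b(Q_{k-r})-M_{k-r}|^p,\qquad p=2,4 .
\end{equation}

For a constant matrix $0<M\le2I$, let $G_M$ be the solution operator of \eqref{eq:pde} with coefficient $M^{-1}$. For singular $M\ge0$, put $G_M=0$. Then $G_M$ is increasing in $M$, $G_{sM}=sG_M$, and
\begin{equation}\label{eq:GM}
\|G_M\|\le C\lmin(M),\qquad \|G_Mf\|_{H^2(D)}\le C\|f\| .
\end{equation}
The first bound is the Poincar\'e inequality in one direction. The second follows, after a linear change of variables, from the inequality $\|\nabla^2u\|\le\|\Delta u\|$ for $u\in H^2\cap H^1_0$ on a convex domain \cite{Gr}. The upscaled solution operator is $G^*=G_{M_\infty}$.

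\section{Upscaling and a multiscale method for random media}
\label{sec:random}

We begin with the convergence of the block quantities.

\begin{theorem}\label{thm:block}
There are absolute constants $C$ and $\alpha_0\in(0,1/8]$ such that every medium of Section \ref{sec:prelim} satisfies
\[
\min\big\{\lmin(M_j),\ |M_j-M_\infty|\big\}\le C2^{-\alpha_0j}\qquad\text{for all }j\ge0 .
\]
\end{theorem}

We note three consequences. First, $\lmin(M_j)\ge|\kappa^*|^{-1}$. Hence $|M_j-M_\infty|\le C2^{-\alpha_0j}$ as soon as $2^{\alpha_0j}>C|\kappa^*|$. Second, if the law of $\kappa$ is invariant under rotation by a right angle, then $M_j$ is scalar and this bound holds for all $j$. Third, \eqref{eq:defect} and \eqref{eq:lln} give
\[
\E|b(Q_{2j})-M_\infty|\le C\big(|M_j-M_\infty|+2^{-j}\big).
\]
So a single block of side $(C|\kappa^*|/\delta)^{C}$ determines $\kappa^*$ to relative accuracy $\delta$ with probability at least $1-\delta$.

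Next we define the multiscale method. It composes a standard basis with harmonic coordinates, as in \cite{AB,OZ}. Fix a square $Q$ that is an $\varepsilon\Z^2$-translate of some $\varepsilon Q_j$, contains the $1$-neighborhood of $D$, and has side at most $C$. With $b$ and $v$ computed from $\kappa_\varepsilon$, let
\begin{equation}\label{eq:coords}
X=(X_1,X_2),\qquad X_i=v\big(Q,b(Q)^{-1}e_i\big),\qquad (X-x)_Q=0 .
\end{equation}
Let $\varphi_k$ be the biquadratic $C^1$ B-splines of the grid $H\Z^2$ that are supported in $D$ at distance at least $H$ from $\partial D$. The space $V_H^{\rm ms}$ is spanned by those functions $\varphi_k\circ X$ that belong to $H^1_0(D)$. It has at most one basis function per coarse cell, and its construction does not use the law of $\kappa$. Let $u_H=G_Hf$ be the Galerkin approximation of $u=G_\varepsilon f$ in $V_H^{\rm ms}$.

\begin{theorem}\label{thm:main}
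There are an absolute constant $\alpha>0$ and a constant $C$ depending only on $D$ with the following property. For every medium of Section \ref{sec:prelim} and every $\varepsilon\in(0,1]$,
\[
\E\,\|G_\varepsilon-G^*\|\le C\varepsilon^{\alpha/2}.
\]
Moreover, for every coarse mesh size $H\in[\varepsilon^\alpha,1]$,
\[
\E\Big[\sup_{\|f\|\le1}\|u-u_H\|_a^2\Big]\le CH^{1/2}.
\]
\end{theorem}

Since the constants do not depend on the medium, the law of $\kappa$ may vary with $\varepsilon$ in any way.

\section{Periodic media and the contrast threshold}
\label{sec:periodic}

In this section $d\in\{2,3\}$, and $\kappa$ is a deterministic, symmetric, $\Z^d$-periodic field with $I\le\kappa\le\eta I$. Its homogenized matrix $\kappa^*$ is given by
\[
\kappa^*\xi\cdot\xi=\min\Big\{\int_Y\kappa\nabla w\cdot\nabla w:\ w-\xi\cdot x\text{ is periodic}\Big\},\qquad Y=(0,1)^d .
\]
Let $L_\varepsilon=-\dv\kappa_\varepsilon\nabla$ and $L^*=-\dv\kappa^*\nabla$ on $L^2(\R^d)$. Put
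\[
\Phi=1\quad\text{if }d=2,\qquad \Phi=1+\log\eta\quad\text{if }d=3 .
\]
For $\xi\in[-\pi,\pi]^d$, let $L(\xi)$ and $L^*(\xi)$ denote $L_1$ and $L^*$ acting on functions with $u(x+z)=e^{i\xi\cdot z}u(x)$, $z\in\Z^d$. Let $\lambda(\xi)$ be the lowest eigenvalue of $L(\xi)$. By scaling and the Bloch decomposition,
\begin{equation}\label{eq:bloch}
\|(L_\varepsilon+1)^{-1}-(L^*+1)^{-1}\|=\varepsilon^2\operatorname*{ess\,sup}_\xi\big\|(L(\xi)+\varepsilon^2)^{-1}-(L^*(\xi)+\varepsilon^2)^{-1}\big\| .
\end{equation}

\begin{theorem}\label{thm:per}
There is an absolute constant $C$ such that
\begin{equation}\label{eq:band}
0\le\frac1{\lambda(\xi)}-\frac1{\kappa^*\xi\cdot\xi}\le C\Phi\qquad(\xi\ne0),
\end{equation}
and, for $0<\varepsilon\le1$,
\[
\|(L_\varepsilon+1)^{-1}-(L^*+1)^{-1}\|\le C\big(\varepsilon+\varepsilon^2\Phi\big).
\]
\end{theorem}

In three dimensions, the classical upscaled equation is therefore valid for every periodic geometry when $\varepsilon^2\log\eta\to0$. It keeps its first-order accuracy up to contrasts of size $e^{1/\varepsilon}$.

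\section{Examples}
\label{sec:examples}

\subsubsection*{Example 1}
The minimum in Theorem \ref{thm:block} cannot be replaced by $|M_j-M_\infty|$. Select each unit cell independently with probability $p$. Let $\kappa=\eta$ on the selected cells and on the stripes $\R\times(\Z+(0,\frac12))$, and let $\kappa=1$ elsewhere.

Fix $j$, and take $p>0$ so small that $Q_j$ contains no selected cell with probability at least $\frac12$. On this event $e_2\cdot b(Q_j)e_2\ge\frac12$. Hence $e_2\cdot M_je_2\ge\frac14$ for all $\eta$.

Next take $J\ge7$ so large that, with probability at least $0.99$, every row of $Q_J$ contains a selected cell. On this event the stripes are connected. As $\eta\to\infty$, the maximizer becomes constant on them, and only the top half row contributes to $e_2\cdot b(Q_J)e_2$. The limit is thus at most $2^{-J-1}$. For large $\eta$ we get $e_2\cdot M_\infty e_2\le e_2\cdot M_Je_2\le0.02$, and so $|M_j-M_\infty|\ge0.2$.

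\subsubsection*{Example 2}
The term $\varepsilon^2\log\eta$ in Theorem \ref{thm:per} is attained by a fiber medium of the kind studied in \cite{BB}. Let $\eta$ be large. Put $\kappa=\eta$ within distance $\eta^{-1/2}$ of the lines $\Z^2\times\R$, and $\kappa=1$ elsewhere. Then $\kappa^*e_3\cdot e_3=(\kappa)_Y\ge3$.

Let $\phi$ vanish on the fibers, equal $1$ at distance at least $\frac14$ from their axes, and be logarithmic in between. The trial function $e^{i\xi\cdot x}\phi$ gives $\lambda(\xi)\le|\xi|^2+C_0/\log\eta$. Take $\xi=se_3$ with $s^2=\max\{C_0/\log\eta,\varepsilon^2\}\le1$. Then $\lambda(\xi)\le2s^2$, whereas $L^*(\xi)\ge3s^2$. The norms of the two resolvents in \eqref{eq:bloch} differ by at least $1/(12s^2)$, and the bounds used are continuous in $\xi$. Therefore
\[
\|(L_\varepsilon+1)^{-1}-(L^*+1)^{-1}\|\ge c\min\{1,\varepsilon^2\log\eta\}
\]
with an absolute $c>0$. In particular, no contrast-independent rate holds in three dimensions, even for periodic media.

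\section{Convergence analysis}
\label{sec:analysis}

We use the following standard facts \cite{GT}. If $\kappa$ is locally bounded and bounded below, then $\kappa$-harmonic functions are continuous and satisfy the maximum principle. Only these qualitative statements are needed in the plane.

\subsection{An auxiliary lemma}

Let $Q$ be a square of side $L$. Its half-open dyadic subsquares of side $2^{-l}L$ are said to be of generation $l$. We write $[g]_l$ for the function equal to $(g)_{Q'}$ on each such square $Q'$, and we set
\[
N_Q(w)=\sum_{l\ge0}2^{-l/2}\big(|[\nabla w]_l|^2\big)_Q^{1/2}.
\]
The next lemma turns a bound on block averages of the gradient into a pointwise bound. It is specific to two dimensions.

\begin{lemma}\label{lem:curve}
Let $X\in H^1(Q)^2$ have $\kappa$-harmonic components, with $(X-x)_Q=0$, and put $N=N_Q(X-x)$. Suppose that the closed square $P$ with center $x_0$ and half side $tL$ lies in $Q$. Then
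\begin{equation}\label{eq:sup1}
|X(x_0)-x_0|_\infty\le L\big(t+Ct^{-1/2}N\big).
\end{equation}
If $\tilde Q,\tilde X,\tilde N$ satisfy the same assumptions with the same $L$ and $P$, then
\begin{equation}\label{eq:sup2}
|X(x_0)-\tilde X(x_0)|_\infty\le CLt^{-1/2}(N+\tilde N).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be a probability measure on $P$ that gives mass at most $r/(tL)$ to each axis-parallel square of side $r$. We first show that every continuous $w\in H^1(Q)$ with $(w)_Q=0$ satisfies
\begin{equation}\label{eq:trace}
\int|w|\,d\mu\le CLt^{-1/2}N_Q(w).
\end{equation}
On the unit square, the mean of $w$ over the left half minus its mean over the square equals $-\int\min\{x_1,1-x_1\}\,\partial_1w$. Apply this identity in both directions. If $Q'$ has generation $l$ and $Q''$ is one of its children, we get
\[
(w)_{Q''}-(w)_{Q'}=2^{-l}L\,(g\cdot\nabla w)_{Q'},
\]
where $|g|\le C$ and $g$ has Lipschitz constant $C2^l/L$ on each child. Expanding $g$ into the differences $[g]_{l+k}-[g]_{l+k-1}$, which are bounded by $C2^{-k}$, gives
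\[
|(w)_{Q''}-(w)_{Q'}|\le C2^{-l}L\sum_{k\ge0}2^{-k}\big(|[\nabla w]_{l+k}|^2\big)_{Q'}^{1/2}.
\]
There are $4^l$ squares of generation $l$, and $\sum_{Q'}\mu(Q')^2\le2^{-l}/t$. By the Cauchy--Schwarz inequality,
\[
\int\big|[w]_{l+1}-[w]_l\big|\,d\mu\le CLt^{-1/2}2^{-l/2}\sum_{k\ge0}2^{-k}\big(|[\nabla w]_{l+k}|^2\big)_Q^{1/2}.
\]
Since $[w]_0=0$ and $[w]_l\to w$ pointwise, summation over $l$ proves \eqref{eq:trace}.

Now let $u$ be $\kappa$-harmonic near $P$, and let $c<u(x_0)$. By the maximum principle, the component of $\{u>c\}$ containing $x_0$ meets $\partial P$. So there is a polygonal path in $P\cap\{u>c\}$ from $x_0$ to $\partial P$. Along it, one coordinate runs over an interval of length $tL$. Map each point of this interval to the first point of the path with that coordinate, and let $\mu$ be the image of the uniform distribution. Then $\mu$ is admissible in \eqref{eq:trace}, and $c\le\int u\,d\mu$.

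For $u=\pm X_i$, write $X_i=x_i+(X_i-x_i)$ and use \eqref{eq:trace}. This gives \eqref{eq:sup1}. For $u=\pm(X_i-\tilde X_i)$, apply \eqref{eq:trace} to $X_i-x_i$ in $Q$ and to $\tilde X_i-x_i$ in $\tilde Q$. This gives \eqref{eq:sup2}.
\end{proof}

\subsection{A stability lemma}

We now show that if $M_j$ is almost constant over a few scales, then it is close to its limit. The lemma will be applied after a change of variables. In this subsection only, we therefore replace $\kappa\ge I$ by $\kappa\ge\Lambda^{-1}I$ with $\Lambda\ge1$, so that $b\le\Lambda I$. Formulas \eqref{eq:basic}--\eqref{eq:defect} and \eqref{eq:lln} are unchanged. Put
\[
\tau_n=\Lambda2^{-n/8}+\sum_{k=1}^n2^{-(n-k)/8}|M_{k-1}-M_k| .
\]

\begin{lemma}\label{lem:stab}
There are absolute constants $\delta_0,\delta_1,\alpha_1>0$ and $C_1$ with the following properties.
\begin{itemize}
\item[(i)] If $\frac12I\le M_n\le2I$ and $\tau_n\le\delta_0$, then $|M_n-M_\infty|\le C_1\tau_n$.
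\item[(ii)] If $\frac34I\le M_{n_0}\le2I$ and $\tau_{n_0}\le\delta_1$, then $|M_n-M_\infty|\le C2^{-\alpha_1(n-n_0)}$ for all $n\ge n_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove (i) in four steps. Write $\delta=\tau_n$. Taking $\delta_0$ small ensures $n\ge4$. By the definition of $\tau_n$,
\begin{equation}\label{eq:history}
\Lambda\le\delta2^{n/8},\qquad |M_{n-l}-M_n|\le\delta2^{l/8},\qquad |M_{n-l}|\le3\cdot2^{l/8}\qquad(0\le l\le n).
\end{equation}

\emph{Step 1: moments.} We claim that
\begin{equation}\label{eq:moments}
\E|b(Q_{n-l})-M_n|^p\le C\delta2^{pl/8},\qquad p=2,4,\quad0\le l\le n .
\end{equation}
Put $m_k=\E|b(Q_k)-M_k|^p$. Let $r\le k\le n$, let $S$ be as in \eqref{eq:lln}, and let $Z=S-b(Q_k)$. Then $0\le Z\le S$ and $\E|Z|\le\tr\E Z\le2|M_{k-r}-M_k|$. Distinguishing whether or not $|S-M_{k-r}|\le|M_{k-r}|$, we find
\[
|Z|^p\le C|M_{k-r}|^{p-1}|Z|+C|S-M_{k-r}|^p .
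\]
Since $b(Q_k)-M_k=(S-M_{k-r})-Z+(M_{k-r}-M_k)$, the bounds \eqref{eq:lln} and \eqref{eq:history} give
\[
m_k\le C2^{-pr}m_{k-r}+C\delta2^{p(n-k+r)/8}.
\]
Fix an absolute $r$ with $C2^{-7pr/8}\le\frac12$. For $k<r$ we have $m_k\le\Lambda^p\le\delta2^{pn/8}$. Induction now gives $m_k\le C\delta2^{p(n-k)/8}$, and \eqref{eq:moments} follows from \eqref{eq:history}.

\emph{Step 2: almost affine coordinates.} Let $Q$ be a $\Z^2$-translate of $Q_n$. Call $Q$ \emph{regular} if $|b(Q')|\le3\cdot2^{3l/4}$ for every $l\ge0$ and every subsquare $Q'$ of generation $l$. For $l>n$ this holds automatically. By \eqref{eq:moments} with $p=4$,
\begin{equation}\label{eq:irregular}
\Prob(Q\text{ is not regular})\le C\sum_{l\ge0}4^l\,\delta2^{l/2}\,2^{-3l}\le C\delta .
\end{equation}
Let $X_Q$ have components $v(Q,M_n^{-1}e_i)$, with $(X_Q-x)_Q=0$, and put $N(Q)=N_Q(X_Q-x)$. For $q=M_n^{-1}e_i$ and $Q'$ of generation $l\le n$, \eqref{eq:basic} gives
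\[
(\nabla v(Q,q))_{Q'}-e_i=\big(\nabla v(Q,q)-\nabla v(Q',q)\big)_{Q'}+\big(b(Q')-M_n\big)q .
\]
We bound the first term by the last inequality in \eqref{eq:basic}, followed by \eqref{eq:defect} and \eqref{eq:history}. We bound the second by \eqref{eq:moments}. This yields
\[
\E\Big[\mathbf 1_{\{Q\text{ regular}\}}\big(|[\nabla X_Q]_l-I|^2\big)_Q\Big]\le C2^{3l/4}\,\delta2^{l/8}+C\delta2^{l/4}\le C\delta2^{7l/8}.
\]
The same bound holds for $l>n$, because $(|\nabla X_Q|^2)_Q\le C\Lambda\le C\delta2^{l/8}$ when $Q$ is regular. Minkowski's inequality gives
\begin{equation}\label{eq:flat}
\E\big[\mathbf 1_{\{Q\text{ regular}\}}N(Q)^2\big]\le C\delta .
\end{equation}

\emph{Step 3: a partition of unity of bounded energy.} Let $\ell=2^{n-4}$. For $z\in\Z^2$, let $K_z=\ell(z+[0,1]^2)$ be a cell with center $c_z$, and let $Q^z=\ell(z+(-8,8)^2)$. Abbreviate $X^z=X_{Q^z}$ and $N_z=N(Q^z)$. By \eqref{eq:sup1} with $t=1/128$, there is an absolute $\nu>0$ such that $N_z\le\nu$ implies
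\begin{equation}\label{eq:close}
|X^z(x)-x|_\infty\le\ell/4\qquad\text{for }|x-c_z|_\infty\le2\ell .
\end{equation}
Call $z$ \emph{good} if $Q^z$ is regular and $N_z\le\nu$, and \emph{bad} otherwise. By \eqref{eq:irregular} and \eqref{eq:flat}, $z$ is bad with probability at most $C\delta$. Sites that are congruent modulo $17$ are independent.

A \emph{cluster} is a connected component of the union of the bad cells. Let $s_y$ be the number of cells in the cluster containing $K_y$, with $s_y=0$ if $y$ is good. There are at most $C^s$ connected sets of $s$ cells containing $K_y$, and each contains at least $s/289$ independent sites. Hence
\[
\Prob(s_y\ge s)\le\min\big\{C\delta,\ C^s(C\delta)^{s/289}\big\},\qquad s\ge1 .
\]
Use the first bound for $s\le578$ and the second for larger $s$. For small $\delta_0$, all clusters are almost surely finite and
\begin{equation}\label{eq:cluster}
\E\,s_y^2\le C\delta .
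\end{equation}

Fix a Lipschitz function $0\le\theta\le1$ that equals $1$ on $[-\frac34,\frac34]^2$ and vanishes outside $(-1,1)^2$. For good $z$, set
\[
\psi_z=\theta\big((X^z-c_z)/\ell\big)\quad\text{for }|x-c_z|_\infty\le2\ell,\qquad\psi_z=0\quad\text{elsewhere}.
\]
For bad $z$, set $\psi_z=0$. Let $z$ be good. By \eqref{eq:close}, $\psi_z=1$ on $K_z$, and $\psi_z=0$ for $|x-c_z|_\infty\ge5\ell/4$. Since $|b(Q^z)|\le3$, we have $\mathcal{E}_{Q^z}(X^z_i)\le C$, and so $\int\kappa\nabla\psi_z\cdot\nabla\psi_z\le C$. Define
\[
\chi_z=\frac{\psi_z}{\max\{1,\sum_{z'}\psi_{z'}\}},\qquad\bar\chi=1-\sum_z\chi_z .
\]
These functions take values in $[0,1]$, and $\bar\chi$ vanishes on all good cells. On $K_y$, only the $\chi_z$ with $|z-y|_\infty\le1$ can be nonzero. Moreover,
\begin{equation}\label{eq:pou}
\mathcal{E}_{K_y}(\chi_z)+\mathcal{E}_{K_y}(\bar\chi)\le C\ell^{-2}.
\end{equation}

\emph{Step 4: gluing.} In each cluster $\mathcal C$, let $x_{\mathcal C}$ be the lexicographically first point. For a unit vector $q$, put
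\[
w=(M_nq)\cdot\Big(\sum_z\chi_zX^z+\sum_{\mathcal C}\mathbf 1_{\mathcal C}\,\bar\chi\,x_{\mathcal C}\Big).
\]
Then $w\in H^1_{\rm loc}(\R^2)$, because $\bar\chi$ vanishes on the boundary of each cluster. By linearity, $v_z:=(M_nq)\cdot X^z$ is a maximizer $v(Q^z,q)$. We claim that
\begin{equation}\label{eq:deficit}
\E\,\Delta_y\le C\delta,\qquad\text{where }\Delta_y=\mathcal{E}_{K_y}\big(w-v(K_y,q)\big).
\end{equation}

Suppose first that $y$ and its eight neighbors are good. On $K_y$ we have $\sum_z\chi_z=1$, and therefore
\[
\nabla w-\nabla v(K_y,q)=\sum_z\chi_z\nabla\big(v_z-v(K_y,q)\big)+\sum_z(v_z-v_y)\nabla\chi_z .
\]
By \eqref{eq:sup2}, $|v_z-v_y|\le C\ell(N_z+N_y)$ on $K_y$. With \eqref{eq:pou}, this gives
\[
\Delta_y\le C\sum_{|z-y|_\infty\le1}\Big(\mathcal{E}_{K_y}\big(v_z-v(K_y,q)\big)+N_z^2\Big).
\]
The cell $K_y$ is a subsquare of generation $4$ of each of these $Q^z$. By \eqref{eq:defect}, \eqref{eq:history} and \eqref{eq:flat}, this case contributes at most $C\delta$ to $\E\Delta_y$.

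The remaining case has probability at most $C\delta$. On $K_y$ we have $|X^z-c_y|\le C\ell$ for every good $z$ with $|z-y|_\infty\le1$. If $K_y\subset\mathcal C$, we also have $|x_{\mathcal C}-c_y|\le C\ell s_y$. Subtract the constant $(M_nq)\cdot c_y$ from $w$ and use \eqref{eq:pou}. We obtain $\mathcal{E}_{K_y}(w)\le C(1+s_y^2)$, so that
\[
\Delta_y\le2|b(K_y)|+C(1+s_y^2)\le C\big(1+s_y^2+|b(K_y)-M_n|^2\big).
\]
By \eqref{eq:cluster} and \eqref{eq:moments}, this case also contributes at most $C\delta$. This proves \eqref{eq:deficit}.

For $j\ge n$, use $w$ as a trial function for $b(Q_j)$ and apply \eqref{eq:response} on each cell:
\[
q\cdot b(Q_j)q\ge\avg_{K_y\subset\overline{Q_j}}\big(q\cdot b(K_y)q-\Delta_y\big).
\]
Taking expectations gives $M_j\ge M_{n-4}-C\delta I\ge M_n-C\delta I$. Letting $j\to\infty$ proves (i).

For (ii), apply (i) at $n_0$. If $\delta_1$ is small, then for all $n\ge n_0$ we have $M_n\ge M_\infty\ge\frac12I$ and
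\[
\tau_n\le\tau_{n_0}+\tr(M_{n_0}-M_\infty)\le(1+2C_1)\delta_1\le\delta_0 .
\]
So (i) applies at every $n\ge n_0$. Summing the definition of $\tau_j$, we get
\[
\sum_{j\ge n}\tau_j\le C\big(\tau_n+\tr(M_n-M_\infty)\big)\le C_2\tau_n
\]
with an absolute $C_2\ge2$. Hence $\sum_{j\ge n+1}\tau_j\le(1-C_2^{-1})\sum_{j\ge n}\tau_j$. Thus $\tau_n$ decays geometrically, and (ii) follows from (i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:block}}

Lemma \ref{lem:stab} needs $M_n$ to be comparable to the identity. We therefore adjust the shape of the blocks as the scale grows.

We will choose absolute constants in the following order: a small $\vartheta>0$, a large integer $K_1$, and a larger integer $K$. We construct matrices $B_0=I,B_1,\dots$. Given $B_n$, let $\gamma_n=10\cdot2^n$, and let $T_n$ be $\gamma_nB_n^{-1/2}$ with its entries rounded to nearest integers. Write $M^{(n)}_j=M^{T_n}_j$. We maintain the properties
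\begin{equation}\label{eq:inv}
2^{-n}I\le B_n\le2^nI,\qquad\det B_n\le(1-\vartheta/4)^n,\qquad M^{(n)}_j\le2^{(nK-j)_+/16}B_n\quad(j\ge0).
\end{equation}
They hold for $n=0$. The rounding error has norm at most $1$. Hence the singular values of $\gamma_n^{-1}B_n^{1/2}T_n$ lie in $[0.9,1.1]$, and those of $T_n$ lie in $[9,11\cdot2^{3n/2}]$.

Let $k_*=nK+K_1$ and $\hat M=M^{(n)}_{k_*}$, so that $\hat M\le B_n$. We stop if $\hat M\ge(1-\vartheta)B_n$.

\emph{The construction stops at stage $n$.} Consider the field
\[
\kappa'(y)=\gamma_n^2\,T_n^{-1}\kappa(T_ny)T_n^{-\top}.
\]
It satisfies (A1), (A2) and $\kappa'\ge2^{-n-1}I$. Its block means are $M'_j=\gamma_n^{-2}T_n^\top M^{(n)}_jT_n$. The eigenvalues of $\gamma_n^{-2}T_n^\top B_nT_n$ lie in $[0.81,1.21]$. Hence $\frac34I\le M'_{k_*}\le2I$ for small $\vartheta$.

We estimate $\tau_{k_*}$ for $\kappa'$, with $\Lambda=2^{n+1}$. The terms with $nK<k\le k_*$ add up to at most $\tr(M'_{nK}-M'_{k_*})\le C\vartheta$. By \eqref{eq:inv}, those with $k\le nK$ add up to at most $C2^{-K_1/8}$. If $K\ge8$, then also $\Lambda2^{-k_*/8}\le2\cdot2^{-K_1/8}$. We fix $\vartheta$ and $K_1$ so that the total is at most $\delta_1$. Lemma \ref{lem:stab}(ii) and $\gamma_n^2|T_n^{-1}|^2\le C2^n$ then give
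\begin{equation}\label{eq:stopped}
|M^{(n)}_J-M_\infty|\le C2^n2^{-\alpha_1(J-k_*)}\qquad(J\ge k_*).
\end{equation}

\emph{The construction continues.} In this case $B_n^{-1/2}\hat MB_n^{-1/2}$ has an eigenvalue below $1-\vartheta$. Set
\[
B_{n+1}=\Big(1+\frac\vartheta8\Big)\frac{\hat M+B_n}2 .
\]
Then $\frac12B_n\le B_{n+1}\le2B_n$ and $B_{n+1}\ge\hat M+\frac\vartheta{16}B_n$. Also
\[
\det B_{n+1}\le(1+\vartheta/8)^2(1-\vartheta/2)\det B_n\le(1-\vartheta/4)\det B_n .
\]
It remains to verify the last property in \eqref{eq:inv}. The matrix $T_n^{-1}T_{n+1}$ and its inverse are bounded by an absolute constant. Let $J=\min\{j,k_*\}$. Decompose the parallelogram $T_n^{-1}T_{n+1}Q_j$ into maximal squares $2^iz+Q_i$ with $z\in\Z^2$ and $0\le i\le J$, and a remainder. For $i<J$, the squares of side $2^i$ lie within distance $C2^i$ of the boundary, so they fill a fraction at most $C2^{i-j}$. The remainder fills a fraction at most $C2^{-j}$. If $K\ge16$, then $I\le2^{nK/16}B_n$. Hence \eqref{eq:subadd} and \eqref{eq:inv} give
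\[
M^{(n+1)}_j\le M^{(n)}_J+C\sum_{0\le i<J}2^{i-j}M^{(n)}_i+C2^{-j}I\le M^{(n)}_J+C2^{J-j}2^{(nK-J)_+/16}B_n .
\]
Take $K\ge2K_1$ large. For $j\ge nK+K/2$, the right side is at most $\hat M+C2^{K_1-K/2}B_n\le B_{n+1}$. For smaller $j$, it is at most
\[
C2^{(nK-j)_+/16}B_n\le2^{((n+1)K-j)/16}B_{n+1}.
\]
So \eqref{eq:inv} holds at stage $n+1$.

\emph{Conclusion.} Since $M_j\le I$, we may assume that $j$ is large. Let $J=\lfloor j/2\rfloor$ and $n_1=\lfloor cj\rfloor$, where $c>0$ is a small absolute constant. Run the construction until it stops or reaches stage $n_1$, and call the last stage $n$. For small $c$ we have $J-k_*\ge j/4$, and \eqref{eq:tile} gives
\[
M_\infty\le M_j\le M^{(n)}_J+C2^{-j/4}I .
\]
If the construction has stopped, \eqref{eq:stopped} gives $|M_j-M_\infty|\le C2^{cj-\alpha_1j/4}+C2^{-j/4}$. Otherwise $n=n_1$ and $M^{(n)}_J\le B_n$, so that $\lmin(M_j)\le(1-\vartheta/4)^{n_1/2}+C2^{-j/4}$. For $c\le\alpha_1/8$, both bounds decay geometrically in $j$. This proves the theorem. \hfill$\square$

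\subsection{Proof of Theorem \ref{thm:main}}

Put $\sigma=\varepsilon^{\alpha_0/4}$ and $\alpha=\alpha_0/400$, so that $H\ge\sigma^{1/100}$. We have $0\le G_H\le G_\varepsilon\le C$ and $\|u-u_H\|_a^2=(f,(G_\varepsilon-G_H)f)$. It therefore suffices to prove that, outside an event of probability at most $C\sigma^{1/2}$,
\begin{equation}\label{eq:goal}
G^*-CH^{1/2}\le G_H\le G_\varepsilon\le G^*+CH^{1/2}.
\end{equation}
The first assertion of the theorem is then the case $H=\varepsilon^\alpha$. We may assume that $\varepsilon$ is small. Below, $b$, $v$ and $\mathcal E$ are computed from $\kappa_\varepsilon$.

Choose $j_0$ with $2^{j_0}$ within a factor $2$ of $\varepsilon^{-1/4}$. Put $M=M_{j_0}$ and $\lambda=\lmin(M)$. Divide $Q$ into dyadic cells $K$, of some generation $l_1$, whose side $h$ is within a factor $2$ of $\varepsilon^{1/8}$. Then $h^{1/2}\le C\sigma^2$. Let $S_K$ be the average of $b$ over the subsquares of $K$ of side $\varepsilon2^{j_0}$. By \eqref{eq:lln}, $\E\max_K|S_K-M|^2\le C\varepsilon$. Thus, outside an event of probability at most $C\sigma$,
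\begin{equation}\label{eq:event1}
|S_K-M|\le\sigma,\qquad b(K)\le S_K\le M+\sigma I\qquad\text{for all }K .
\end{equation}

\emph{Step 1: the upper bound.} Let $\tilde M=M+\sigma I$ and $g=\tilde M^{-1}\nabla G_{\tilde M}f$. Extend $g$ and $u=G_\varepsilon f$ by zero to $Q$. By \eqref{eq:GM}, $\|g\|_{H^1(D)}\le C\sigma^{-1}\|f\|$. The cell averages $g_K$ of $g$ therefore approximate $g$ in $L^2(Q)$ with error at most $Ch^{1/2}\sigma^{-1}\|f\|\le C\sigma\|f\|$. Since $\|\nabla u\|\le C\|f\|$, we obtain
\[
(f,u)=2\int g\cdot\nabla u-a(u,u)\le\sum_K|K|\,g_K\cdot b(K)g_K+C\sigma\|f\|^2\le\int g\cdot\tilde Mg+C\sigma\|f\|^2 .
\]
The last integral equals $(f,G_{\tilde M}f)$. Hence $G_\varepsilon\le G_{\tilde M}+C\sigma$.

If $\lambda\le H^{1/2}$, then \eqref{eq:GM} bounds all three operators in \eqref{eq:goal} by $CH^{1/2}$, and we are done. From now on, let $\lambda>H^{1/2}\ge\sigma^{1/200}$. Theorem \ref{thm:block} then gives $|M-M_\infty|\le C\sigma$. Thus $|\kappa^*|\le2/\lambda$ and $\tilde M\le(1+C\sigma/\lambda)M_\infty$. This proves the last inequality in \eqref{eq:goal}.

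\emph{Step 2: the coordinates.} The matrix $Z=\avg_KS_K-b(Q)$ is nonnegative, and $\E Z\le M-M_\infty$. Outside a further event of probability at most $C\sigma^{1/2}$, we have $|Z|\le\sigma^{1/2}$. Now $Z$ is the sum of the nonnegative matrices $\avg_K(S_K-b(K))$ and $\avg_Kb(K)-b(Q)$. By \eqref{eq:event1}, \eqref{eq:defect} and $b\le I$,
\begin{equation}\label{eq:event2}
|b(Q)-M|+\avg_K|b(K)-M|^2\le C\sigma^{1/2},\qquad\avg_K\mathcal{E}_K\big(v(Q,q)-v(K,q)\big)\le\sigma^{1/2}|q|^2 .
\end{equation}
In particular $|b(Q)^{-1}|\le2/\lambda$, and the coordinates \eqref{eq:coords} satisfy $\mathcal{E}_Q(X_i)\le2/\lambda$. For $q=b(Q)^{-1}e_i$,
\[
(\nabla X_i)_K-e_i=\big(\nabla v(Q,q)-\nabla v(K,q)\big)_K+\big(b(K)-b(Q)\big)q .
\]
By \eqref{eq:event2}, $(|[\nabla X]_l-I|^2)_Q^{1/2}\le C\sigma^{1/4}/\lambda$ for $l=l_1$, and hence for all $l\le l_1$. The generations $l>l_1$ contribute at most $Ch^{1/2}\lambda^{-1/2}$ to $N_Q(X-x)$. So $N_Q(X-x)\le C\sigma^{1/4}/\lambda$. Applying \eqref{eq:sup1} with $t=\sigma^{1/6}$, we find
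\begin{equation}\label{eq:rho}
|X-x|\le C\rho\quad\text{on the cells that meet }\overline D,\qquad\rho:=\sigma^{1/6}/\lambda\le\sigma^{1/7}.
\end{equation}
For small $\varepsilon$ we have $C\rho<H/2$. Thus every $\varphi_k\circ X$ belongs to $H^1_0(D)$.

\emph{Step 3: the lower bound.} Let $\|f\|=1$ and $u^*=G^*f$. Multiply $u^*$ by a cutoff that vanishes within distance $CH$ of $\partial D$, and take a spline quasi-interpolant. By \eqref{eq:GM} and inverse inequalities, this gives $\varphi\in\operatorname{span}\{\varphi_k\}$ with
\[
\|\nabla(u^*-\varphi)\|^2\le CH,\qquad A:=\|\varphi\|_{W^{2,\infty}}\le CH^{-2}.
\]
Write $\|\varphi\|_*^2=\int\kappa^*\nabla\varphi\cdot\nabla\varphi$. For a cell $K$ that meets $D$, let $p_K$ be the value of $\nabla\varphi$ at its center, and put $q_K=b(Q)^{-1}p_K$. Then $p_K\cdot X=v(Q,q_K)$. By \eqref{eq:rho}, $|(\nabla\varphi)(X)-p_K|\le C\rho A$ on $K$. The chain rule, the triangle inequality and \eqref{eq:event2} give
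\[
\|\varphi\circ X\|_a\le\Big(\sum_K|K|\,q_K\cdot b(K)q_K\Big)^{1/2}+C\sigma^{1/4}\lambda^{-1}A+C\rho\lambda^{-1/2}A .
\]
By \eqref{eq:event1} and \eqref{eq:event2}, $q_K\cdot b(K)q_K\le(1+C\sigma^{1/2}/\lambda)\,p_K\cdot\kappa^*p_K$. Also $|p_K-\nabla\varphi|\le ChA$ on $K$, and $\|\varphi\|_*\le C\lambda^{-1/2}A$. Therefore $\|\varphi\circ X\|_a\le\|\varphi\|_*+C\rho\lambda^{-1/2}A$, and
\[
\|\varphi\circ X\|_a^2\le\|\varphi\|_*^2+C\rho\lambda^{-1}H^{-4}\le\|\varphi\|_*^2+CH .
\]
Similarly, $|(f,\varphi\circ X-\varphi)|\le C\rho A\le CH$. By the variational characterization of the Galerkin solution,
\[
(f,G_Hf)\ge2(f,\varphi)-\|\varphi\|_*^2-CH=(f,G^*f)-\|u^*-\varphi\|_*^2-CH .
\]
Finally, $\|u^*-\varphi\|_*^2\le CH/\lambda\le CH^{1/2}$. This proves \eqref{eq:goal} and the theorem. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:per}}

The contrast enters only through the following estimate. Here $B_R$ is the ball of radius $R$ about the origin.

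\begin{lemma}\label{lem:osc}
Let $d\in\{2,3\}$ and $I\le\kappa\le\eta I$. If $u\in H^1(B_{4R})$ is real and $-\dv(\kappa\nabla u)=g$, then
\[
\osc_{B_R}u\le C_R\,\Phi^{1/2}\big(\|\nabla u\|_{L^2(B_{4R})}+\|g\|_{L^2(B_{4R})}\big).
\]
\end{lemma}

\begin{proof}
By scaling, take $R=1$. Let $u_1\in H^1_0(B_4)$ solve the equation with source $g$. Since $d\le3$, Stampacchia's estimate gives $\|u_1\|_{L^\infty}+\|\nabla u_1\|\le C\|g\|$. This estimate uses only $\kappa\ge I$. We may therefore assume that $g=0$, that $u$ has mean zero, and that $\|\nabla u\|=1$.

The set $\Sigma$ of radii $r\in(2,3)$ with $\|u\|_{H^1(\partial B_r)}\le C$ has measure at least $\frac12$. If $d=2$, then $|u|\le C$ on these circles, and the maximum principle completes the proof.

Let $d=3$ and $t\ge1$. The Moser--Trudinger inequality on the two-dimensional sphere gives
\[
\int_{\partial B_r}e^{2tu}\le Ce^{Ct^2}\qquad(r\in\Sigma).
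\]
The function $w=e^{tu}$ is a positive subsolution. The cutoff $\chi(x)=|\Sigma\cap(|x|,3)|/|\Sigma|$ equals $1$ on $B_2$, and its gradient vanishes almost everywhere outside $\{|x|\in\Sigma\}$. Testing with $\chi^2w$ gives
\[
\int|\nabla(\chi w)|^2\le\int w^2\,\kappa\nabla\chi\cdot\nabla\chi\le C\eta\,e^{Ct^2}.
\]
Moser's iteration with the exponents $p_k=2\cdot3^k$, for which $\sum_k1/p_k=\frac34$, gives $\sup_{B_1}w\le C\eta^{3/4}\|w\|_{L^2(B_2)}$. With the Poincar\'e inequality for $\chi w$, we obtain $t\sup_{B_1}u\le C(\Phi+t^2)$. Take $t=\Phi^{1/2}$, and repeat the argument for $-u$.
\end{proof}

Fix $\xi\ne0$, and write $\lambda=\lambda(\xi)$ and $\lambda^*=\kappa^*\xi\cdot\xi$. Let $w$ be the minimizer that defines $\lambda^*$. The trial function $e^{iw}$ shows that $\lambda\le\lambda^*$. Put $s=(\Phi\lambda)^{1/2}$. If $s$ exceeds a small absolute constant, then $1/\lambda\le C\Phi$ and \eqref{eq:band} holds. So assume that $s$ is small.

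Let $u$ be an eigenfunction for $\lambda$ with $\|u\|_{L^2(Y)}=1$. Apply Lemma \ref{lem:osc} with $R=16$ to its real and imaginary parts. This gives $\osc_{B_{16}}u\le Cs$. Since $|u|$ is periodic, $|u|=1+O(s)$ on $\R^d$. After multiplying $u$ by a constant of modulus one, we can write $u=re^{i\phi}$, with $r=|u|$ and $\phi$ continuous, and with $|\phi|\le Cs$ on $B_{16}$.

The increment $\phi(x+e_k)-\phi(x)$ is a constant that is congruent to $\xi_k$ modulo $2\pi$ and is of size $O(s)$. It therefore equals $\xi_k$, so $\phi-\xi\cdot x$ is periodic. With $E=\int_Y\kappa\nabla r\cdot\nabla r$, we get
\begin{equation}\label{eq:polar}
\lambda=E+\int_Yr^2\,\kappa\nabla\phi\cdot\nabla\phi\ge E+\lambda^*\min r^2 .
\end{equation}
In particular $\lambda^*\le2\lambda$.

We now improve the bound on $r$. We have $\operatorname{Re}u=r\cos\phi$, so $\|\nabla\operatorname{Re}u\|_{L^2(B_{16})}\le C(E^{1/2}+s\lambda^{1/2})$. Also $r-\operatorname{Re}u=O(s^2)$ on $B_{16}$. Lemma \ref{lem:osc} with $R=4$, applied to $\operatorname{Re}u$, gives
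\[
\osc_Yr\le C\big((\Phi E)^{1/2}+s^2\big).
\]
Since $\int_Yr^2=1$, the same bound holds for $1-\min r^2$. Inserting it into \eqref{eq:polar} and using Young's inequality, we find
\[
\lambda^*-\lambda\le-E+C\lambda(\Phi E)^{1/2}+C\Phi\lambda^2\le C\Phi\lambda^2 .
\]
Dividing by $\lambda\lambda^*\ge\lambda^2$ proves \eqref{eq:band}.

It remains to estimate \eqref{eq:bloch}. Let $P$ and $P^*$ be the orthogonal projections onto a first eigenfunction $u$ of $L(\xi)$ and onto $e^{i\xi\cdot x}$. Both $L(\xi)$ and $L^*(\xi)$ dominate $-\Delta$, which is at least $\pi^2$ on the orthogonal complement of $e^{i\xi\cdot x}$. Hence
\[
\Big\|(L(\xi)+\varepsilon^2)^{-1}-\frac P{\lambda+\varepsilon^2}\Big\|\le\pi^{-2},\qquad
\Big\|(L^*(\xi)+\varepsilon^2)^{-1}-\frac{P^*}{\lambda^*+\varepsilon^2}\Big\|\le\pi^{-2},\qquad
\|P-P^*\|\le\frac{\lambda^{1/2}}\pi .
\]
The norm on the right side of \eqref{eq:bloch} is therefore at most
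\[
\frac2{\pi^2}+\frac{\lambda^{1/2}}{\pi(\lambda+\varepsilon^2)}+\Big(\frac1\lambda-\frac1{\lambda^*}\Big)\le C\big(\varepsilon^{-1}+\Phi\big).
\]
Multiplying by $\varepsilon^2$ completes the proof. \hfill$\square$

\end{document}
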